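\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\bC{\mathbf C}
\def\bR{\mathbf R}
\def\cO{\mathcal O}
\def\tr{\operatorname{tr}}
\def\td{\operatorname{td}}
\def\Sym{\operatorname{Sym}}
\def\Ric{\operatorname{Ric}}
\def\ch{\mathrm{ch}}
\def\KKK{\mathrm{K3}}
\def\Kum{\mathrm{Kum}}
\def\OG{\mathrm{OG}}
\def\sigmabar{{\overline\sigma}}
\def\inner#1{\left\langle #1\right\rangle}

\title[Second Betti number of hyperkähler sixfolds]{A gap theorem for the second Betti number of hyperkähler sixfolds}
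\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that no compact hyperkähler manifold of complex dimension six has second Betti number between $13$ and $22$. Combined with recent work of Fu, Wang, Wang and Zheng, this shows that every hyperkähler sixfold with $b_2>12$ is deformation equivalent to the Hilbert cube of a K3 surface. The proof rests on a new inequality for the Chern numbers, which comes from a Hodge--Riemann relation for triple products of the Atiyah class. We also determine the Chern numbers of all sixfolds whose second Chern class lies in the Verbitsky component.
\end{abstract}
\maketitle

\section{Introduction}
Few deformation types of irreducible compact hyperkähler manifolds are known, and one would like to understand to what extent this scarcity is forced by topology. The model result is due to Guan \cite{Guan}: the second Betti number of a hyperkähler fourfold is either equal to $23$ or at most $8$. Besides an upper bound, this provides a wide gap, which isolates the Hilbert square of a K3 surface from all other possible examples.

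In dimension six the known deformation types are $\Kum_3$, $\OG_6$ and $\KKK^{[3]}$, with $b_2=7$, $8$ and $23$. Beckmann--Song \cite{BS} and Sawon \cite{SawonTop} found a conditional upper bound for $b_2$ in every dimension by projecting $c_2$ to the Verbitsky component, the subalgebra of cohomology generated by $H^2$. For sixfolds, Fu--Wang--Wang--Zheng \cite[Theorem~1.1]{FWWZ} recently proved that $b_2\le 23$, and Fu--Wang--Zheng \cite[Theorem~1.1]{FWZ} proved that $b_2=23$ holds only for the $\KKK^{[3]}$-type. To our knowledge, no value between $3$ and $22$ had been excluded.

Our main result is that a gap exists in dimension six as well.

\begin{theorem}
\label{thm:gap}
There is no hyperkähler sixfold $X$ with $13\le b_2(X)\le 22$. Hence, by \cite{FWWZ,FWZ}, a hyperkähler sixfold is either of $\KKK^{[3]}$-type or satisfies $b_2(X)\le 12$.
\end{theorem}

The known examples suggest that $12$ can be lowered to $8$. We do not prove this; see Section~\ref{sec:further}.

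The theorem follows from inequalities between Chern and Hodge numbers. It is convenient to write the three Chern numbers of a sixfold $X$ as
\begin{equation}
\label{eq:chern}
\begin{gathered}
\int_Xc_2^3=N(1-6s+8t),\qquad
\int_Xc_2c_4=\frac N2(1-11s+28t),\\
\int_Xc_6=\frac N6(1-21s+138t).
\end{gathered}
\end{equation}
This determines rational numbers $N\neq0$, $s$ and $t$, see Proposition~\ref{prop:chern}. In terms of the Rozansky--Witten invariants of the necklace graphs, $s=-b_{\Theta\Theta_2}/b_{\Theta^3}$ and $t=b_{\Theta_3}/b_{\Theta^3}$.

\begin{theorem}
\label{thm:inequalities}
Let $X$ be a hyperkähler sixfold and put $h\coloneqq h^{3,1}(X)-h^{1,1}(X)$.
\begin{enumerate}
\item We have
\begin{equation}
\label{eq:first}
\frac{2h+3}{9(h+14)}\le s\le\frac1{b_2(X)+4}.
\end{equation}
\item For every $\lambda\in\bR$ we have
\begin{equation}
\label{eq:second}
\frac{(1-2\lambda s)^2}{b_2(X)+2}-s-\lambda^2s^2+\frac35(3\lambda^2+4\lambda-2)\,t\ge0.
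\end{equation}
\end{enumerate}
\end{theorem}

The upper bound in \eqref{eq:first} is the inequality of \cite{BS,SawonTop}. For the types $\KKK^{[3]}$ and $\OG_6$, both bounds in \eqref{eq:first} are attained, and \eqref{eq:second} is an equality at $\lambda=1$.

Let us explain the role of \eqref{eq:second}. On a fourfold, $\chi(\cO_X)$ and $\chi(\Omega_X^1)$ determine all Chern numbers, so a single inequality suffices for Guan's argument. On a sixfold one parameter remains free, and we need a lower bound for $t$. We obtain it by applying the Hodge--Riemann relations to certain classes in $H^3(X,T_X^{\otimes5})$. This requires the classes to be orthogonal to $H^1(X,T_X^{\otimes5})$, a group that we cannot compute. The key observation, Proposition~\ref{prop:vanishing}, is that in dimension six this orthogonality is automatic.

Beckmann and Song ask when $c_2$ lies in the Verbitsky component, and they give a numerical criterion \cite[Theorem~1.1]{BS}. For sixfolds we can list the solutions.

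\begin{corollary}
\label{cor:verbitsky}
Let $X$ be a hyperkähler sixfold whose second Chern class lies in the Verbitsky component. Then either $X$ is of $\KKK^{[3]}$-type, or it has the Chern numbers of $\OG_6$ and satisfies $b_2=8$, $b_3=0$ and $h^{3,1}=12$.
\end{corollary}

We also confirm the signs of the Chern character numbers predicted in \cite[Section~5.5]{BS}.

\begin{corollary}
\label{cor:signs}
On every hyperkähler sixfold, the numbers $\int_X\ch_2^3$, $\int_X\ch_2\ch_4$ and $\int_X\ch_6$ are negative.
\end{corollary}

Section~\ref{sec:calculus} sets up the tensor calculus that we use. Theorem~\ref{thm:inequalities} is proved in Section~\ref{sec:inequalities}, and the remaining statements in Section~\ref{sec:betti}.

\subsection*{Relation to other work}
The idea of playing a Hodge--Riemann inequality against the Riemann--Roch formula is Guan's \cite{Guan}. The calculus of Section~\ref{sec:calculus} is Rozansky--Witten theory in the form given by Kapranov \cite{Kapranov} and Roberts--Willerton \cite{RW}. It was applied to characteristic numbers by Hitchin--Sawon \cite{HS}, and combined with Lefschetz decompositions by Jiang \cite{Jiang}. The Hodge theory that we need is due to Verbitsky \cite{Verbitsky}. A conditional form of the bound $b_2\le23$ goes back to Sawon \cite{SawonSix}.

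The classification results \cite{FWZ,FWZhigh} use Lagrangian fibrations, provided by the solution of the hyperkähler SYZ conjecture \cite{EM}. Theorem~\ref{thm:inequalities} and the first sentence of Theorem~\ref{thm:gap} use no fibration and are independent of \cite{EM,FWWZ,FWZ,FWZhigh}.

\section{Rozansky--Witten calculus}
\label{sec:calculus}
From now on $X$ is a hyperkähler sixfold with holomorphic tangent bundle $T$ and symplectic form $\sigma$. We put
\[
m\coloneqq b_2(X)-2=h^{1,1}(X)\ge1.
\]

\subsection{Tensors}
A \emph{tensor of degree $q$ and rank $r$}, where $q\equiv r\pmod 2$, is an element of $H^q(X,T^{\otimes r})$. Following \cite{Kapranov,RW}, we regard $T$ as an odd object and use the Koszul sign rule. Then $\sigma$ becomes a symmetric form $\delta$, and all our tensors are even. Cup products, permutations of factors and contractions therefore obey the usual rules for tensors on a Euclidean space, except that the trace of the identity is
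\[
\delta_{aa}=-6.
\]
We use index notation, with repeated indices contracted, and write $\phi\cdot\psi$ for the full contraction of two tensors of the same rank. The words symmetric and antisymmetric always refer to this calculus. Thus a symmetric tensor is a class in $H^q(X,\bigwedge^rT)\simeq H^{r,q}(X)$.

The tensors of rank $0$ form the ring $\bC[\sigmabar]/(\sigmabar^4)$. By the Bochner principle and the invariant theory of the symplectic group, the tensors of degree $0$ are spanned by products of copies of $\delta$. Two further rules are specific to dimension six.

\begin{lemma}
\label{lem:rank}
\leavevmode
\begin{enumerate}
\item A traceless symmetric tensor of rank $4$ is zero.
\item Let $\phi_{abc,a'b'c'}$ be symmetric and traceless in each of its two triples of indices. It may carry further indices. Then
\[
\phi_{abc,abe}+\phi_{abe,abc}=-\tfrac13\delta_{ce}\,\phi_{abl,abl}.
\]
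\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bigwedge^k_0\subset\bigwedge^k\bC^6$ be the kernel of the contraction with the symplectic form. The first statement follows from $\bigwedge^4_0=0$. The $\mathrm{Sp}_6(\bC)$-module $\bigwedge^3_0\otimes\bigwedge^3_0$ is the sum of irreducible modules of dimensions $1$, $21$, $84$ and $90$, so it does not contain the $14$-dimensional module $\bigwedge^2_0$. Hence the left hand side in (2) is a multiple of $\delta_{ce}$. Taking the trace gives the coefficient.
\end{proof}

The Atiyah class of $T$, represented by the curvature of a hyperkähler metric, is an antisymmetric tensor $f_{abc}$ of degree $1$. It is non-zero, since $\chi(\cO_X)\ne0$. Let $A_k$ be the antisymmetric matrix with entries $(A_k)_{ab}=f_{kab}$, and let $A_k^{(l)}$ denote its action on the $l$-th index of a tensor. The naturality of the Atiyah class says that \emph{every} tensor $\phi$, say of rank $r$, is invariant \cite{Kapranov,RW}:
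\begin{equation}
\label{eq:invariance}
\big(A_k^{(1)}+\dots+A_k^{(r)}\big)\phi=0.
\end{equation}
We put
\[
F_{abcd}\coloneqq f_{abe}f_{cde},\qquad K_{ab}\coloneqq f_{acd}f_{bcd},\qquad\Theta\coloneqq f\cdot f=\tr K.
\]
For $\phi=f$, equation \eqref{eq:invariance} is the Jacobi identity
\begin{equation}
\label{eq:jacobi}
F_{abcd}=F_{acbd}-F_{bcad},\qquad\text{or equivalently}\qquad[A_a,A_b]=-f_{abc}A_c.
\end{equation}

\subsection{Hodge--Riemann relations}
The following statement is a reformulation of results of Verbitsky. We give the details because the signs matter.

\begin{proposition}
\label{prop:HR}
The spaces of tensors carry real structures, compatible with all operations, for which $\delta$ and $f$ are real. The class $\Theta$ is a non-zero multiple of $\sigmabar$. Moreover, let $\phi\neq0$ be a real tensor of degree $q\le3$ and rank $r$, and assume that $\psi\cdot\phi=0$ for all tensors $\psi$ of degree $q-2$ and rank $r$. Then
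\[
(-1)^{(q+r)/2}\,\phi\cdot\phi\in\bR_{>0}\,\Theta^q.
\]
\end{proposition}
\begin{proof}
Let $J$ be a second complex structure of the hyperkähler metric, anticommuting with the given one. Composing $J$ with complex conjugation gives a parallel antiunitary operator $\iota$ on $T$ and on $(0,q)$-forms. We scale $\sigma$ so that $\iota\sigma=\sigma$. On $T^{\otimes r}$-valued $(0,q)$-forms we have $\iota^2=(-1)^{q+r}=1$. The operator $\iota$ commutes with the tensor operations, and it fixes the curvature, which is real and $J$-invariant.

The Levi-Civita connection on $T^{\otimes r}$ is hyperholomorphic. By \cite[Section~4]{Verbitsky}, the operators $\bar\partial$ and $\bar\partial_J=\pm\iota\bar\partial\iota^{-1}$ on $(0,*)$-forms with values in such a bundle have the same Laplacian, and this Laplacian commutes with multiplication by $\sigmabar$. So $\iota$ commutes with the harmonic projection. Its action on harmonic forms gives the required real structures.

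If $\phi$ satisfies the hypothesis, then $\sigmabar^{4-q}\phi=0$ by Serre duality. The harmonic representative of $\phi$ is therefore primitive with respect to $\sigmabar$ at every point. At a given point, consider the Hermitian form
\[
\gamma\longmapsto(\gamma\cdot\iota\gamma)\,\sigmabar^{3-q}/\sigmabar^3
\]
on primitive $T^{\otimes r}$-valued $(0,q)$-forms. Up to sign, it is a tensor product of non-zero invariant Hermitian forms on irreducible representations of the holonomy group. Hence it is definite, say of sign $\varepsilon(q,r)$. Integrating, we find that $\varepsilon(q,r)\,\phi\cdot\phi$ is a positive multiple of $\sigmabar^q$.

Since $\delta\cdot\delta=-6$, tensoring with $\delta$ shows that $\varepsilon(q,r+2)=-\varepsilon(q,r)$. Choose a unitary basis of $(0,1)$-forms of the shape $e_1,\iota e_1,\dots,e_3,\iota e_3$ and a non-zero vector $v$. Testing on $(e_1\otimes v)\cdots(e_q\otimes v)$ gives $\varepsilon(q,q)=\varepsilon(1,1)^q$. The hypothesis is empty for $\phi=f$, so $\Theta$ is a non-zero multiple of $\sigmabar$ of sign $\varepsilon(1,3)=-\varepsilon(1,1)$. The sign of $\phi\cdot\phi$ relative to $\Theta^q$ is thus $(-1)^{(r-q)/2+q}$.
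\end{proof}

In identities between tensors of rank $0$ we will usually suppress the power of $\Theta$, which is determined by the degree. We define real numbers $s$ and $t$ by
\[
\tr K^2=-s\,\Theta^2,\qquad\tr K^3=t\,\Theta^3.
\]
By Proposition~\ref{prop:HR}, the space $H^1(X,T)$ has a real basis $\alpha^1,\dots,\alpha^m$ with $\alpha^I\cdot\alpha^J=-\delta^{IJ}\Theta$. (Capital superscripts label basis elements, and $\delta^{IJ}$ is the ordinary Kronecker symbol.) By \eqref{eq:invariance} we have $A_k\alpha^I=0$. Hence the symmetric tensor $P_{ab}\coloneqq-\sum_I\alpha^I_a\alpha^I_b$ of degree $2$ satisfies
\begin{equation}
\label{eq:P}
\tr P=m\Theta,\qquad P^2=\Theta P,\qquad PA_k=0,\qquad PK=0.
\end{equation}

\subsection{Chern numbers}
We encode symmetrized indices by a formal vector variable $x$. For instance, $A_x=x_kA_k$, and $S(x)=S_{ab}x_ax_b$ for a symmetric tensor $S$ of rank $2$.

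\begin{lemma}
\label{lem:identities}
\leavevmode
\begin{enumerate}
\item Every symmetric tensor $S$ of rank $2$ satisfies $SA_x=A_xS=A_{Sx}$.
\item We have $A_aA_a=-K$ and $A_aA_xA_a=-\frac12KA_x$.
\item Arrange $A_a,A_a,A_b,A_b,A_c,A_c$ on a circle and join equal letters by chords. The trace of the resulting product is $-t$, $-t/2$, $-t/4$ or $0$, according as $0$, $1$, $2$ or $3$ pairs of chords cross.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:invariance}, $S$ commutes with all $A_k$. This says that $S$ can be moved from one index of $f$ to any other, which is (1). The first formula in (2) is the definition of $K$. For the second, \eqref{eq:jacobi} gives
\[
(A_aA_kA_a)_{ij}=-F_{piqj}f_{kpq}=-\tfrac12F_{pqij}f_{kpq}=-\tfrac12K_{ke}f_{eij}.
\]
The first three cases of (3) follow from (2). In the last case we use that $[A_a,A_b]$ is a combination of the $A_k$, so that
\[
\tr(A_aA_bA_cA_aA_bA_c)-\tr(A_aA_bA_cA_bA_aA_c)=-\tfrac12\tr(KA_aA_b[A_a,A_b])=\tfrac14t.
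\]
The second trace on the left has two crossings and equals $-t/4$.
\end{proof}

The next formulas are well known, compare \cite[Section~5]{SawonTop}. Put
\begin{equation}
\label{eq:kappa}
\kappa\coloneqq-\chi(X,\Omega^1_X)=2h^{1,1}-2h^{1,2}+h^{1,3}=3m+h-b_3(X).
\end{equation}

\begin{proposition}
\label{prop:chern}
The Chern numbers of $X$ are given by \eqref{eq:chern}, where $N(1-3s)=41472$. Moreover,
\begin{equation}
\label{eq:line}
10368\,t=\kappa-120+3(696-\kappa)s.
\end{equation}
\end{proposition}
\begin{proof}
Let $p_k\coloneqq\frac12(-1)^k(2k)!\,\ch_{2k}$, so that $p_1=c_2$, $p_2=c_2^2-2c_4$ and $p_3=c_2^3-3c_2c_4+3c_6$. The Chern character is the trace of the exponential of the Atiyah class, and the trace of our calculus is minus the ordinary one. Up to the $k$-th power of a non-zero constant, $p_k$ therefore corresponds to $-2^{k-1}\tr A_x^{2k}$. The integral of a class in $H^{6,6}(X)$ is a fixed multiple of the sum over the $15$ pairings of its six indices.

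By Lemma~\ref{lem:identities}, this sum equals $1-6s+8t$ for $K(x)^3$, it equals $\frac52(4t-s)$ for $K(x)\tr A_x^4$, and it equals $-(5+\frac62+\frac34)t$ for $\tr A_x^6$. So there is a number $N$ with
\begin{equation}
\label{eq:powersums}
\int_Xp_1^3=N(1-6s+8t),\qquad\int_Xp_1p_2=5N(s-4t),\qquad\int_Xp_3=35Nt.
\end{equation}
This is equivalent to \eqref{eq:chern}. We have
\[
\td=\exp\Big(\frac{p_1}{12}+\frac{p_2}{1440}+\frac{p_3}{90720}\Big),\qquad\ch(\Omega_X^1)=6-p_1+\frac{p_2}{12}-\frac{p_3}{360},
\]
so the Hirzebruch--Riemann--Roch theorem gives
\[
4=\chi(\cO_X)=\frac{N(1-3s)}{10368},\qquad\kappa=\frac{N(1-15s+72t)}{288}-24.
\]
Eliminating $N$ yields \eqref{eq:line}.
\end{proof}

\section{The inequalities}
\label{sec:inequalities}
This section contains the proof of Theorem~\ref{thm:inequalities}. We apply Proposition~\ref{prop:HR} for $(q,r)=(2,2)$, $(2,4)$ and $(3,5)$, where the signs are $+$, $-$ and $+$.

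\subsection{Degree two}
We begin with the inequality of \cite{BS,SawonTop}, whose proof is short in the present notation.

\begin{proposition}
\label{prop:BS}
We have $s\le1/(m+6)$. Equality holds if and only if $c_2$ lies in the Verbitsky component. In this case $t=s^2$, and $\kappa$ equals
\[
\kappa_0(m)\coloneqq120-\frac{1728\,m}{(m+3)(m+6)}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:P}, the real tensor $z\coloneqq K+(\Theta\delta-P)/(m+6)$ satisfies $\tr z=0$ and $zP=0$. Hence
\[
0\le z\cdot z=\tr(zK)=\frac1{m+6}-s,
\]
with equality if and only if $z=0$. If $z=0$, then $\tr(zK^2)=0$ gives $t=s^2$, and \eqref{eq:line} gives $\kappa=\kappa_0(m)$.

The class $c_2$ is a non-zero multiple of $K$. It lies in the Verbitsky component if and only if $K=a\Theta\delta+\sum b_{IJ}\alpha^I\otimes\alpha^J$ for some constants $a$ and $b_{IJ}=b_{JI}$. This holds if $z=0$. Conversely, given such an expression, $K\alpha^I=0$ forces $b_{IJ}=a\delta^{IJ}$, and taking the trace gives $a=-1/(m+6)$.
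\end{proof}

\begin{proposition}
\label{prop:h}
We have $s\ge\dfrac{2h+3}{9(h+14)}$.
\end{proposition}
\begin{proof}
Since $\bigwedge^3T=\bigwedge^3_0T\oplus T$, the traceless symmetric tensors of degree $1$ and rank $3$ form a space of dimension $h$. Choose a real basis $\xi^1,\dots,\xi^h$ with $\xi^I\cdot\xi^J=\delta^{IJ}\Theta$, and put
\[
M^{IJ}_{ab}\coloneqq\xi^I_{acd}\xi^J_{bcd},\qquad U^{IJ}_{abcd}\coloneqq\xi^I_{abe}\xi^J_{cde},\qquad U\coloneqq\sum_IU^{II},\qquad E_{abcd}\coloneqq U_{acbd}-U_{adbc}.
\]
Lemma~\ref{lem:rank}~(2) gives $M^{IJ}+M^{JI}=-\frac13\delta^{IJ}\Theta\delta$. It follows that
\begin{equation}
\label{eq:quartic}
U^{IJ}_{abcd}+U^{IJ}_{cdab}+U^{IJ}_{acbd}+U^{IJ}_{bdac}+U^{IJ}_{adbc}+U^{IJ}_{bcad}
=\tfrac16\delta^{IJ}\Theta\,(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}).
\end{equation}
Indeed, the two sides are symmetric and have the same trace, so Lemma~\ref{lem:rank}~(1) applies.

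Let $\mu\coloneqq U\cdot U=\sum_{I,J}\tr(M^{IJ}M^{JI})$. Let $\nu\coloneqq U_{abcd}U_{acbd}$, which is the sum over $I,J$ of the contractions of $\xi^I,\xi^I,\xi^J,\xi^J$ along the edges of a tetrahedron. Summing \eqref{eq:quartic} over $I=J$ and contracting with $U$ gives
\[
2\mu+4\nu=\tfrac13h^2.
\]
Next we contract \eqref{eq:quartic} with $U^{IJ}$ and sum over $I$ and $J$. The first two terms contribute $\sum\tr(M^{II}M^{JJ})=-h^2/6$ and $\sum\tr(M^{IJ}M^{IJ})=-h/3-\mu$, so
\[
-\tfrac16h^2-\tfrac13h-\mu+4\nu=\tfrac13h.
\]
Thus $\mu=(h^2-4h)/18$ and $\nu=(h^2+2h)/18$, and $E\cdot E=2(\mu-\nu)=-2h/3$.

Now contract \eqref{eq:invariance} for $\xi^I$ with $A^{(1)}_k\xi^I$ and sum over $I$. We get $\sum_I\tr(KM^{II})+2F_{abcd}U_{adbc}=0$, that is, $E\cdot F=-h/6$. Finally, $F\cdot F=\tr K^2=-s$.

Both $E$ and $F$ have the symmetries of a Riemann curvature tensor. Their Ricci tensors are $E_{abcb}=\frac h6\Theta\delta_{ac}$ and $F_{abcb}=K_{ac}$. For two such tensors $W$ and $W'$, the usual formula for the traceless (Weyl) parts reads in dimension $-6$
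\[
W_0\cdot W'_0=W\cdot W'+\tfrac12\Ric W\cdot\Ric W'+\tfrac1{28}(\tr\Ric W)(\tr\Ric W').
\]
We obtain
\[
F_0\cdot F_0=\frac1{28}-\frac{3s}2,\qquad E_0\cdot F_0=-\frac{5h}{42},\qquad E_0\cdot E_0=-\frac{h(h+14)}{21}.
\]
By Proposition~\ref{prop:HR}, the square of $F_0-\frac5{2(h+14)}E_0$ is non-positive. This means that
\[
\frac{3s}2\ge\frac1{28}+\frac{25h}{84(h+14)}=\frac{2h+3}{6(h+14)}.\qedhere
\]
\end{proof}

\subsection{A vanishing result}
We call a tensor $\zeta_{abc,ij}$ of rank $5$ \emph{admissible} if it is symmetric in $a,b,c$, antisymmetric in $i,j$, and all its traces vanish.

\begin{proposition}
\label{prop:vanishing}
For every admissible tensor $\zeta$ of degree $1$, the tensors
\[
v_{abck}\coloneqq\zeta_{abc,ij}f_{ijk}\qquad\text{and}\qquad w_{abjk}\coloneqq\zeta_{abc,ij}f_{cik}
\]
are zero.
\end{proposition}
\begin{proof}
We may assume that $\zeta$ is real. Put
\[
\Gamma_{ce,ip}\coloneqq\zeta_{abc,ij}\zeta_{abe,pj},\qquad\eta\coloneqq K_{ip}\Gamma_{cc,ip},
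\]
and note that $w\cdot w=F_{ciep}\Gamma_{ce,ip}$. Contracting \eqref{eq:invariance} for $\zeta$ with $-A_k^{(4)}\zeta$ gives
\begin{equation}
\label{eq:casimir}
3F_{ceip}\Gamma_{ce,ip}-\eta+F_{ipjq}\,\zeta_{abc,ij}\,\zeta_{abc,pq}=0.
\end{equation}
By \eqref{eq:jacobi} and the antisymmetry in $i,j$, the last term equals $\frac12F_{ijpq}\zeta_{abc,ij}\zeta_{abc,pq}=\frac12v\cdot v$. For the first term, \eqref{eq:jacobi} and Lemma~\ref{lem:rank}~(2) give
\begin{align*}
F_{ceip}\Gamma_{ce,ip}&=F_{ciep}(\Gamma_{ce,ip}-\Gamma_{ec,ip})\\
&=F_{ciep}\big(2\Gamma_{ce,ip}+\tfrac13\delta_{ce}\Gamma_{ll,ip}\big)=2\,w\cdot w+\tfrac13\eta.
\end{align*}
So $\eta$ cancels in \eqref{eq:casimir}, and we are left with
\[
12\,w\cdot w+v\cdot v=0.
\]
The tensors $v$ and $w$ are real of degree $2$ and rank $4$. They are orthogonal to all tensors of degree $0$, because every complete contraction of $\zeta\otimes f$ involves a trace of $\zeta$. By Proposition~\ref{prop:HR} both squares are non-positive. Hence both vanish, and $v=w=0$.
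\end{proof}

\subsection{Degree three}
A tensor $Y_{abc,ij}$ which is symmetric in $a,b,c$ and antisymmetric in $i,j$ is the same as a cubic polynomial $Y(x)$ with values in antisymmetric matrices. On matrix-valued polynomials of equal degree we use the pairing
\[
\inner{Y,Y'}\coloneqq Y_{ij}(\partial)\,Y'_{ij}(x),
\]
which for cubics equals $6\,Y\cdot Y'$. Multiplication by $S(x)$ is adjoint to $S(\partial)$. In particular, multiplication by $|x|^2=x_ax_a$ is adjoint to $\Delta=\partial_a\partial_a$.

We consider the following three real tensors of degree $3$:
\[
Y_P\coloneqq P(x)A_x,\qquad Y_K\coloneqq K(x)A_x,\qquad Y_F\coloneqq-\tfrac45A_x^3.
\]

\begin{proposition}
\label{prop:gram}
The Gram matrix of the traceless parts of $Y_P,Y_K,Y_F$ is
\[
G=\begin{pmatrix}
\frac12m(m+4)&m(\frac12-s)&-ms\\[2pt]
m(\frac12-s)&\frac12-4s+6t&6t-s\\[2pt]
-ms&6t-s&\frac{18}5t
\end{pmatrix}.
\]
It is positive semidefinite.
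\end{proposition}
\begin{proof}
For symmetric tensors $S$ and $S'$ of rank $2$, Lemma~\ref{lem:identities} gives
\begin{equation}
\label{eq:derivatives}
\begin{aligned}
S(\partial)\big(S'(x)A_x\big)&=\big(2\tr(SS')+4SS'\big)A_x,\\
S(\partial)Y_F&=-\tfrac85S\,(A_aA_aA_x+A_aA_xA_a+A_xA_aA_a)=4SKA_x.
\end{aligned}
\end{equation}
In particular $\Delta(|x|^2A_x)=-8A_x$ and
\begin{equation}
\label{eq:laplacians}
\Delta Y_P=2m\Theta A_x,\qquad\Delta Y_K=(2\Theta+4K)A_x,\qquad\Delta Y_F=4KA_x.
\end{equation}
For $Y$ in the real span of $Y_P,Y_K,Y_F$ put $Y^0\coloneqq Y+\frac18|x|^2\Delta Y$. Then $\Delta Y^0=0$. Since $A_xx=0$, we also have $Y^0_{ij}x_j=0$, and applying $\Delta$ gives $\partial_jY^0_{ij}=0$. So $Y^0$ is admissible, and it is the traceless part of $Y$.

We check the hypothesis of Proposition~\ref{prop:HR} for $Y^0$. The admissibility conditions define a parallel $\iota$-stable subbundle of $T^{\otimes5}$, which is therefore an orthogonal direct summand. So it suffices to show that $\zeta\cdot Y^0=0$ for every admissible $\zeta$ of degree $1$. As $\zeta$ is traceless, $\zeta\cdot Y^0=\zeta\cdot Y$. The products $\zeta\cdot Y_P$ and $\zeta\cdot Y_K$ contain the contraction $\zeta_{abc,ij}f_{cij}$, a trace of $v$. The product $\zeta\cdot Y_F$ contains the contraction $\zeta_{abc,ij}f_{cik}=w_{abjk}$. All three vanish by Proposition~\ref{prop:vanishing}. Hence $\inner{Y^0,Y^0}\ge0$.

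It remains to compute the entries. We have
\[
\inner{Y^0,Y'^0}=\inner{Y^0,Y'}=\inner{Y,Y'}+\tfrac18\inner{\Delta Y,\Delta Y'}.
\]
Since $\inner{A_x,SA_x}=\tr(SK)$, equations \eqref{eq:derivatives} give
\[
\inner{S(x)A_x,S'(x)A_x}=2\Theta\tr(SS')+4\tr(SS'K),\qquad\inner{S(x)A_x,Y_F}=4\tr(SK^2).
\]
The number $\inner{A_x^3,A_x^3}$ is minus the sum of the six traces $\tr(A_aA_bA_cA_{a'}A_{b'}A_{c'})$, where $(a',b',c')$ runs through the permutations of $(a,b,c)$. These have $0,1,1,2,2,3$ crossings, so $\inner{A_x^3,A_x^3}=\frac52t$. Using \eqref{eq:P} and \eqref{eq:laplacians}, we find
\[
G=\begin{pmatrix}2m&0&0\\0&4t-2s&4t\\0&4t&\frac85t\end{pmatrix}
+\begin{pmatrix}\frac12m^2&m(\frac12-s)&-ms\\m(\frac12-s)&\frac12-2s+2t&2t-s\\-ms&2t-s&2t\end{pmatrix}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequalities}]
Part (1) is the combination of Propositions~\ref{prop:BS} and~\ref{prop:h}. For part (2), put $\epsilon\coloneqq1/(m+4)$, and project $Y_K^0-Y_F^0$ and $Y_F^0$ to the orthogonal complement of $Y_P^0$. By Proposition~\ref{prop:gram}, the Gram matrix of the two projections is
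\[
\begin{pmatrix}\frac12-2s-\frac{12}5t&\frac{12}5t-s\\[2pt]\frac{12}5t-s&\frac{18}5t\end{pmatrix}
-\frac{2m}{m+4}\begin{pmatrix}\frac14&-\frac s2\\[2pt]-\frac s2&s^2\end{pmatrix}=2G',
\]
where
\[
G'\coloneqq\begin{pmatrix}\epsilon-s-\frac65t&\frac65t-2\epsilon s\\[2pt]\frac65t-2\epsilon s&\frac95t-(1-4\epsilon)s^2\end{pmatrix}.
\]
Thus $G'$ is positive semidefinite. Its value on the vector $(1,\lambda)$ is the left hand side of \eqref{eq:second}.
\end{proof}

\begin{example}
\label{ex:known}
The known sixfolds have the following invariants, see \cite{GS,MRS,SawonTop}.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|ccc|ccc|cc|}
\hline
&b_2&b_3&h&c_2^3&c_2c_4&c_6&s&t\\
\hline
\KKK^{[3]}&23&0&1&36800&14720&3200&1/27&1/729\\
\OG_6&8&0&6&30720&7680&1920&1/12&1/144\\
\Kum_3&7&8&1&30208&6784&448&1/12&5/864\\
\hline
\end{array}
\]
In the first two rows both inequalities \eqref{eq:first} are equalities, and $G'$ has rank one. For $\Kum_3$ the matrix $G'$ is very close to being degenerate:
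\[
\det G'=\frac1{48}\cdot\frac{17}{2592}-\Big(\frac5{432}\Big)^2=\frac{51-50}{373248}.
\]
\end{example}

\section{The second Betti number}
\label{sec:betti}
We now compare two bounds for $h$. The two sides of \eqref{eq:first} give the upper bound
\begin{equation}
\label{eq:upper}
h\le\frac{108-3m}{2m+3}.
\end{equation}
If equality holds, then $s=1/(m+6)$. A lower bound comes from \eqref{eq:second}.

\begin{lemma}
\label{lem:lower}
Assume that $11\le m\le21$. Put $\lambda=2$ if $m\le19$, and $\lambda=17/10$ otherwise. Then
\begin{equation}
\label{eq:lower}
h\ge\kappa_0(m)-3m-\frac{13824\,(m+9)}{(m+3)(m+4)(m+6)}\cdot\frac{(\lambda-1)^2}{3\lambda^2+4\lambda-2}.
\end{equation}
\end{lemma}
\begin{proof}
Write $\epsilon=1/(m+4)$, $s_0=1/(m+6)$ and $c=\frac35(3\lambda^2+4\lambda-2)>0$, and consider the polynomial
\[
Q(y)\coloneqq\epsilon(1-2\lambda y)^2-y-\lambda^2y^2+c\,\frac{\kappa-120+3(696-\kappa)y}{10368}.
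\]
By \eqref{eq:second} and \eqref{eq:line} we have $Q(s)\ge0$, and $s\le s_0$. We claim that $Q$ is increasing for $y\le s_0$. In this range
\[
Q'(y)\ge\frac{c\,(696-\kappa)}{3456}-1-4\lambda\epsilon-2\lambda^2(1-4\epsilon)s_0.
\]
If $m\le19$, then $\kappa\le3m+h\le60$ by \eqref{eq:kappa} and \eqref{eq:upper}. As $\epsilon\le\frac1{15}$ and $s_0\le\frac1{17}$, the right hand side is at least $\frac{636}{320}-1-\frac8{15}-\frac{88}{255}>0$. For $m=20$ we have $\kappa\le61$, and it exceeds $0.016$. For $m=21$ we have $\kappa\le64$, and it exceeds $0.026$. This proves the claim, so $Q(s_0)\ge0$.

If $\kappa$ is replaced by $\kappa_0(m)$, the fraction in the definition of $Q(s_0)$ becomes $s_0^2$. Expanding, we get
\[
Q(s_0)=\frac{4(m+9)(\lambda-1)^2}{5(m+4)(m+6)^2}-c\,\frac{m+3}{m+6}\cdot\frac{\kappa_0(m)-\kappa}{10368}.
\]
The lemma follows, since $h\ge\kappa-3m$ by \eqref{eq:kappa}.
\end{proof}

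\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The following table lists the right hand side of \eqref{eq:lower}, rounded down to two decimals, and the integer part of the right hand side of \eqref{eq:upper}.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|ccccccccccc|}
\hline
b_2=m+2&13&14&15&16&17&18&19&20&21&22&23\\
\hline
h\ge&2.83&3.46&3.83&3.96&3.86&3.55&3.07&2.41&1.60&1.19&0.06\\
h\le&3&2&2&2&1&1&1&1&1&1&1\\
\hline
\end{array}
\]
This excludes $14\le b_2\le22$. If $b_2=13$, then $h=3$, and \eqref{eq:upper} is an equality. Proposition~\ref{prop:BS} then gives $\kappa=\kappa_0(11)>40$, whereas $\kappa\le3m+h=36$. This proves the first assertion. The second follows because $b_2\le23$ by \cite[Theorem~1.1]{FWWZ}, with equality only for the $\KKK^{[3]}$-type by \cite[Theorem~1.1]{FWZ}.
\end{proof}

\begin{remark}
For $b_2=23$ the table gives $h=1$, so \eqref{eq:upper} is again an equality. Hence $c_2$ lies in the Verbitsky component, and $X$ has the Chern numbers of $\KKK^{[3]}$. This step of \cite{FWZ} can thus be carried out without a Lagrangian fibration.
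\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:verbitsky}]
By Theorem~\ref{thm:gap} we may assume that $m\le10$. By Proposition~\ref{prop:BS}, the number $\kappa_0(m)=\kappa$ is an integer. This leaves $m=3$ and $m=6$, with $\kappa=24$ in both cases. If $m=3$, then \eqref{eq:kappa} gives $h\ge15$, while \eqref{eq:upper} gives $h\le11$. So $m=6$, and the same two formulas give $6+b_3=h\le6$. Thus $b_3=0$ and $h^{3,1}=12$. Finally $s=1/12$ and $t=1/144$, so $X$ has the Chern numbers of $\OG_6$ by Proposition~\ref{prop:chern}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:signs}]
We have to show that the three numbers \eqref{eq:powersums} are positive. By \eqref{eq:first} we have $0<s\le1/7$, so $N>0$. The lower right entry of $G'$ is non-negative, so $t>0$. This settles the first and the third number. By \eqref{eq:line}, the inequality $4t<s$ is equivalent to $\kappa(1-3s)<120+504s$. It holds because $m\le21$ and $h\le21$, so that $\kappa\le84$.
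\end{proof}

\section{Further discussions}
\label{sec:further}
The values $9\le b_2\le12$ remain open, and the inequalities of Theorem~\ref{thm:inequalities} alone cannot exclude them. Indeed, take $h=3$ and $b_3=0$, and define $t$ by \eqref{eq:line}. Then \eqref{eq:first} and \eqref{eq:second} hold for
\[
(b_2,s)=(9,\tfrac1{15}),\quad(10,\tfrac1{15}),\quad(11,\tfrac1{16}),\quad(12,\tfrac1{17}).
\]
One could enlarge the Gram matrix by the tensor $E_{ialb}x_ax_b(A_x)_{lj}$, to which Proposition~\ref{prop:vanishing} also applies. This introduces the new unknowns $\xi^I_{abc}K_{bc}$, and it adds nothing when $h=0$. We expect that reaching the bound $8$ needs a further geometric input.

The cancellation of $\eta$ in the proof of Proposition~\ref{prop:vanishing} relies on Lemma~\ref{lem:rank}~(2), which is special to dimension six. We do not know whether the traceless parts of $Y_P$, $Y_K$ and $Y_F$ are primitive in higher dimensions as well. If they are, the computation of Proposition~\ref{prop:gram} gives an inequality between $b_2$ and the generalized Fujiki constants of characteristic classes of degree at most six.

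\end{document}
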